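\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sublinear growth in the Kreiss matrix theorem]{The Kreiss matrix theorem, fractional Ces\`aro means and uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A10, 15A60, 47A35, 47D06, 65M12}
\keywords{Kreiss matrix theorem, Ces\`aro means, subordination, $C_0$-semigroups, uniformly convex spaces}

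\begin{abstract}
We prove that the dependence on the dimension in the Kreiss matrix theorem is sublinear: the powers of an $N\times N$ matrix with Kreiss constant $K$ are bounded by $CKN^{1-c/K^2}$, where $c,C>0$ are absolute constants. This solves a problem studied by Nikolski, who treated matrices with unimodular spectrum. The order $K^{-2}$ of the gap is optimal. The method consists in subordinating the powers and the Ces\`aro means of an operator to a $C_0$-semigroup, whose averages we estimate through uniform convexity. It also shows that every Kreiss bounded operator on a super-reflexive space is Ces\`aro bounded of some order $\alpha<1$, uniformly Kreiss bounded and mean ergodic.
\end{abstract}

\maketitle

\section*{Introduction}

A bounded operator $T$ on a complex Banach space $X$ is \emph{Kreiss bounded}, with constant $K\ge1$, if its spectrum lies in the closed unit disc and
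$$
\|(\lambda-T)^{-1}\|\le\frac{K}{|\lambda|-1},\qquad |\lambda|>1.
$$
Every power bounded operator has this property. In 1962, in his work on the stability of difference schemes, Kreiss \cite{Kreiss} proved the converse for matrices, with a bound which depends only on $K$ and on the dimension. In other words, the quantity
$$
P(N,K):=\sup\{\|T^n\|\,:\,n\ge0,\ T\in\C^{N\times N}\text{ is Kreiss bounded with constant }K\}
$$
is finite. Here $\C^N$ carries the Euclidean norm.

The size of $P(N,K)$ has been studied ever since. Tadmor \cite{Tadmor} obtained a bound which is linear in $N$, and the work of LeVeque and Trefethen \cite{LT} and of Spijker \cite{Spijker} led in 1991 to
$$
P(N,K)\le eKN.
$$
The examples in \cite{LT} which show that this is sharp need $K\to\infty$. For fixed $K$, linear growth does occur if the Euclidean norm is replaced by the maximum norm \cite{Kraai}. In the Euclidean case McCarthy and Schwartz \cite{MS} gave logarithmic lower bounds. In 2003 Spijker, Tracogna and Welfert \cite{STW} showed that for each $\gamma<1$ there is a $K$ such that $P(N,K)$ grows at least like $N^\gamma$. It remained to decide whether, for each fixed $K$, the growth is sublinear. Nikolski \cite{Nikolski} devoted a paper to this problem in 2013, and proved sublinear growth for matrices with unimodular spectrum and uniformly bounded multiplicity. His proof relies on the geometry of bases of eigenvectors. To our knowledge, the general case has remained open.

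Here we solve the problem with no assumption on the spectrum, and we find the order of the gap in the exponent:
$$
K^{-1}N^{1-25/K^2}\le P(N,K)\le 300\,K\,N^{1-1/(10240K^2)},\qquad N\in\N.
$$
The upper bound holds for all $K\ge1$ (Theorem \ref{matrix}) and the lower bound for $K\ge10$ (Theorem \ref{lower}). Sublinear bounds also hold for matrix exponentials, and for the $\ell^p$ norms with $1<p<\infty$.

A second question concerns the Ces\`aro means of order $\alpha>0$,
$$
M_n^\alpha(T):=\frac1{k^{\alpha+1}(n)}\sum_{j=0}^nk^\alpha(n-j)T^j,\qquad\text{where}\quad \sum_{n=0}^\infty k^\alpha(n)\zeta^n=(1-\zeta)^{-\alpha}.
$$
One says that $T$ is \emph{$(C,\alpha)$-bounded} if these means are bounded in $n$. Strikwerda and Wade \cite{SW1,SW2} showed that $T$ is Kreiss bounded exactly when its rotations $\gamma T$, $|\gamma|=1$, are uniformly $(C,2)$-bounded, and that in general Banach spaces order $2$ cannot be replaced by order $1$. The condition of order $1$ is equivalent to the so-called uniform Kreiss boundedness \cite{MSZ}. Cohen, Cuny, Eisner and Lin \cite{CCEL} proved that, for a Kreiss bounded operator on a reflexive space, the means of every order $\alpha>1$ converge strongly. We reach and cross the endpoint $\alpha=1$ on all super-reflexive spaces: there is $\alpha<1$ such that
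$$
\sup_{n\ge0,\ |\gamma|=1}\|M_n^\alpha(\gamma T)\|<\infty,
$$
and these means converge strongly (Theorem \ref{cesaro}). In particular, Kreiss boundedness and uniform Kreiss boundedness coincide on Hilbert spaces.

Our use of a semigroup resembles that of Abadias and Miana \cite{AM}, who estimate the discrete Ces\`aro operators of fractional order by writing them as averages of $C_0$-semigroups. We attach to $T$ a $C_0$-semigroup $(S(t))_{t\ge0}$ on $L^2([0,1);X)$. Up to a multiple of the identity, the powers and the Ces\`aro means of $T$ are compressions of the subordinated operators
$$
\mathcal S_a(c)=\int_0^\infty e^{-at}\,\widehat c(t)\,S(t)\,dt,\qquad a>0,
$$
see section \ref{susp}. The semigroups in \cite{AM} are contractive, so that one may take norms inside the integral. Ours is in general unbounded, and the main step is a substitute for that estimate. If $X$ is uniformly convex, there is $\eps>0$ such that
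$$
\|\mathcal S_a(c)\|\le CK\,(|E|/a)^{1-\eps}\qquad\text{whenever }|c|\le\mathbf 1_E,
$$
see Theorem \ref{main}. It is essential that $E$ is an arbitrary bounded measurable set. For a matrix we take a level set of the resolvent, whose measure is controlled by the dimension.

The way in which we use convexity goes back to the estimates for basic sequences of McCarthy and Schwartz \cite{MS}, Gurarii and Gurarii \cite{GG} and James \cite{James}, the first two of which are also the tools of \cite{Nikolski}. We have no basis projections, and we replace them by a single resolvent adapted to the set $E$.

The growth in $n$, rather than in $N$, has its own literature. On Hilbert spaces the bound $\|T^n\|=O(n/\sqrt{\log n})$ was proved in \cite{BM} and \cite{CCEL}, and logarithmic gains on $L^p$ spaces in \cite{Cuny}. We also recall a recent preprint of Arnold \cite{Arnold} with the bound $O(n^{1-\eps})$ on Hilbert spaces and for positive operators on $L^p$. Our method gives this bound on every super-reflexive space, and we claim no priority in those two cases. Note that a bound in $n$ does not control $P(N,K)$, since the largest power of an $N\times N$ matrix may occur arbitrarily late.

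\medskip
\noindent{\bf Notation.} We put $\N_0:=\N\cup\{0\}$ and $\C_+:=\{z\in\C:\re z>0\}$. The Lebesgue measure of $E\subset\R$ is $|E|$, its indicator function is $\mathbf 1_E$, and $\widehat c(t):=\int_\R c(s)e^{-ist}ds$. Banach spaces are complex and nonzero, and $\langle x,y\rangle$ denotes the duality between $X$ and $X^*$. The modulus of convexity of $X$ is
$$
\delta_X(\eta):=\inf\{1-\|u+v\|/2\,:\,\|u\|\le1,\ \|v\|\le1,\ \|u-v\|\ge\eta\},\qquad0<\eta\le2,
$$
and $X$ is uniformly convex if $\delta_X>0$. For a Hilbert space, $\delta_X(\eta)=1-\sqrt{1-\eta^2/4}\ge\eta^2/8$. Since every $X$ contains a copy of $\C$, we always have $\delta_X(\eta)\le\eta^2/4$. If $X$ is uniformly convex, then $X$ is reflexive and the Bochner space $L^2([0,1);X)$ is uniformly convex \cite{Day}. Every super-reflexive space has an equivalent uniformly convex norm \cite{Enflo}.

\section{Measurable sets and oscillatory integrals}\label{tech}

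We begin with three elementary lemmas in which no operators appear. The first one separates a fixed proportion of an arbitrary set by means of a rational function of degree one.

\begin{lemma}\label{cut}
Let $m>0$ and let $E\subset\R$ be a bounded measurable set with $|E|=33m$. There exist $s_0\in\R$, $h\ge4m$ and disjoint measurable sets $E_1,E_2\subset E$ of measure $m$ such that the function
$$
g(s):=\frac{h}{h-i(s-s_0)},\qquad s\in\R,
$$
satisfies $|g-1|\le1/8$ on $E_1$ and $|g|\le1/4$ on $E_2$.
\end{lemma}

\begin{proof}
The function $(u,v)\mapsto|E\cap[u,v]|$ is continuous and $E$ is bounded. Hence there is a closed interval $\Delta$ of least length with $|E\cap\Delta|=m$. Let $s_0$ be its centre and $\ell\ge m$ its length. Every interval of length $\ell$ meets $E$ in measure at most $m$, for otherwise it would contain a shorter interval meeting $E$ in measure $m$. Therefore $\Delta':=[s_0-16\ell,s_0+16\ell]$ satisfies $|E\cap\Delta'|\le32m$, and we may choose $E_2\subset E\setminus\Delta'$ with $|E_2|=m$.

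Put $E_1:=E\cap\Delta$ and $h:=4\ell$. Then $|g(s)-1|\le|s-s_0|/h\le1/8$ on $E_1$, and $|g(s)|\le h/|s-s_0|\le1/4$ on $E_2$.
\end{proof}

\begin{lemma}\label{rec}
Let $K>0$, $0<\delta\le1/64$ and $\eps:=\delta/5$. Suppose that $\beta:(0,\infty)\to[0,\infty)$ satisfies
$$
\beta(m)\le Km,\qquad\beta(33m)\le2(1-\delta)\max\{\beta(m),K\}+\beta(31m),\qquad m>0.
$$
Then $\beta(m)\le2Km^{1-\eps}$ for all $m>0$.
\end{lemma}

\begin{proof}
The conclusion holds on $(0,33]$ because $33^\eps\le2$. Suppose that it holds on $(0,m_0]$, where $m_0\ge33$, and let $m_0<33m\le\frac{33}{31}m_0$. Then $1<m<31m\le m_0$, so that
$$
\beta(33m)\le2Km^{1-\eps}\left(2(1-\delta)+31^{1-\eps}\right).
$$
By the mean value theorem, and since $\log33<4$,
$$
33^{1-\eps}-31^{1-\eps}\ge2(1-\eps)33^{-\eps}\ge2(1-\eps)(1-4\eps)\ge2(1-\delta).
$$
Thus the conclusion holds on $(0,\frac{33}{31}m_0]$, and the lemma follows by induction.
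\end{proof}

The dimension will enter through the next result. Counting the solutions of $\re r=\xi$ is the classical device of \cite{LT,Spijker}; we apply it only after a truncation.

\begin{lemma}\label{osc}
Let $N\in\N$, $B>0$ and $0<\eps<1$. Let either $\Omega=\R$ and $t>0$, or $\Omega=\R/2\pi\Z$ and $t\in\N$. Let $r\in C^1(\Omega)$, with $r(s)\to0$ as $|s|\to\infty$ in the first case. Assume that
\begin{itemize}
\item[(i)] $\int_E|r(s)|\,ds\le B(t|E|)^{1-\eps}$ for every set $E\subset\Omega$ of finite measure;
\item[(ii)] each of the functions $\re r$ and $\im r$ is constant or takes every value at most $2N$ times.
\end{itemize}
Then
$$
\left|\int_\Omega e^{ist}r(s)\,ds\right|\le10BN^{1-\eps},
$$
where the integral is improper if $\Omega=\R$.
\end{lemma}

\begin{proof}
Put $\tau:=BtN^{-\eps}$ and $E:=\{|r|>\tau\}$. If $|E|\ge N/t$, the integral of $|r|$ over a subset of $E$ of measure $N/t$ would exceed $\tau N/t=BN^{1-\eps}$, against (i). Hence $|E|<N/t$, and $\int_E|r|\le BN^{1-\eps}$.

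Let $u$ be $\re r$ or $\im r$, and let $u_1:=\max\{-\tau,\min\{u,\tau\}\}$. Since $|u-u_1|\le|r|\mathbf 1_E$, we have $\int_\Omega|u-u_1|\le BN^{1-\eps}$. The function $u_1$ is locally Lipschitz. If $u$ is not constant, Banach's indicatrix formula and (ii) give
$$
\int_\Omega|u_1'(s)|\,ds=\int_{-\tau}^\tau\#\{s:u(s)=\xi\}\,d\xi\le4N\tau,
$$
and the bound $4N\tau$ is trivial if $u$ is constant. An integration by parts, in which the boundary terms vanish, yields
$$
\left|\int_\Omega e^{ist}u_1(s)\,ds\right|\le\frac{4N\tau}t=4BN^{1-\eps}.
$$
So each of $\re r$ and $\im r$ contributes at most $5BN^{1-\eps}$.
\end{proof}

\section{Operators subordinated to Kreiss semigroups}\label{subord}

Throughout this section $A$ is a closed operator on $X$ whose resolvent $R(z):=(z-A)^{-1}$ exists on $\C_+$ and satisfies
\begin{equation}\label{halfplane}
\|R(z)\|\le\frac K{\re z},\qquad z\in\C_+,
\end{equation}
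for some $K\ge1$. Given $a>0$ and a bounded measurable function $c$ with bounded support, we define
$$
\mathcal S_a(c):=\int_\R c(s)R(a+is)\,ds.
$$
If $A$ generates a $C_0$-semigroup $(S(t))_{t\ge0}$ with growth bound at most $0$, then $R$ is its Laplace transform, and Fubini's theorem gives
\begin{equation}\label{HP}
\mathcal S_a(c)x=\int_0^\infty e^{-at}\,\widehat c(t)\,S(t)x\,dt,\qquad x\in X.
\end{equation}
When $|c|\le\mathbf 1_E$, the triangle inequality shows that $\|\mathcal S_a(c)\|\le K|E|/a$. Uniform convexity lowers the exponent.

\begin{theorem}\label{main}
Let $X$ be uniformly convex, let $A$ satisfy \eqref{halfplane}, and put $\eps:=\frac15\delta_X\left(\frac1{4K}\right)$. If $a>0$, $E\subset\R$ is a bounded measurable set and $|c|\le\mathbf 1_E$, then
$$
\|\mathcal S_a(c)\|\le2K\left(\frac{|E|}a\right)^{1-\eps}.
$$
\end{theorem}

\begin{proof}
The operator $A/a$ also satisfies \eqref{halfplane}. After the substitution $s=as'$ we may therefore assume that $a=1$, and we write $\mathcal S=\mathcal S_1$. Set $\delta:=\delta_X(1/(4K))$, so that $0<\delta\le1/64$, and define
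$$
\beta(m):=\sup\{\|\mathcal S(c)\|\,:\,|c|\le\mathbf 1_E,\ E\text{ bounded},\ |E|\le m\},\qquad m>0.
$$
Clearly $\beta(m)\le Km$. By Lemma \ref{rec}, it is enough to fix $m>0$ and to prove that
\begin{equation}\label{step}
\beta(33m)\le2(1-\delta)b+\beta(31m),\qquad\text{where }b:=\max\{\beta(m),K\}.
\end{equation}

Let $|c|\le\mathbf 1_E$ with $E$ bounded and $|E|\le33m$. Enlarging $E$, we may suppose that $|E|=33m$. Take $s_0$, $h$, $E_1$, $E_2$ and $g$ from Lemma \ref{cut}, and put
$$
c_1:=c\mathbf 1_{E_1},\qquad c_2:=c\mathbf 1_{E_2},\qquad U:=\mathcal S(c_1),\qquad V:=\mathcal S(c_2).
$$
Then $\|U\|\le b$, $\|V\|\le b$ and $\|\mathcal S(c)-U-V\|\le\beta(31m)$. Thus \eqref{step} will follow from
\begin{equation}\label{gain}
\|Ux+Vx\|\le2(1-\delta)b,\qquad\|x\|\le1.
\end{equation}

Consider the point $w:=1+h+is_0$, for which $\|hR(w)\|\le K$. Since $w-(1+is)=h-i(s-s_0)$, the resolvent identity reads
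$$
hR(w)R(1+is)=g(s)\left(R(1+is)-R(w)\right),\qquad s\in\R.
$$
We multiply by $c_1-c_2$ and integrate to get
$$
hR(w)(U-V)=U+\mathcal S((g-1)c_1)-\mathcal S(gc_2)-\left(\int_\R g\,(c_1-c_2)\,ds\right)R(w).
$$
By Lemma \ref{cut} and the definition of $\beta$,
$$
\|\mathcal S((g-1)c_1)\|\le\frac b8,\qquad\|\mathcal S(gc_2)\|\le\frac b4.
$$
As $|g|\le1$ on $\R$, $|g|\le1/4$ on $E_2$ and $h\ge4m$, the last term has norm at most
$$
\frac{5m}4\cdot\frac Kh\le\frac{5K}{16}\le\frac{5b}{16}.
$$
Consequently,
\begin{equation}\label{apart}
K\|Ux-Vx\|\ge\|Ux\|-\frac{11}{16}\,b,\qquad\|x\|\le1.
\end{equation}

If $\|Ux\|\le\frac{15}{16}b$, then $\|Ux+Vx\|\le2(1-\frac1{32})b$, and \eqref{gain} holds. Otherwise \eqref{apart} shows that the vectors $Ux/b$ and $Vx/b$ of the unit ball are at distance at least $1/(4K)$. Then \eqref{gain} follows from the definition of $\delta$.
\end{proof}

\begin{corollary}\label{scalar}
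Under the hypotheses of Theorem \ref{main}, let $x\in X$ and $y\in X^*$ have norm at most $1$. Then
$$
\int_E|\langle R(a+is)x,y\rangle|\,ds\le2K\left(\frac{|E|}a\right)^{1-\eps}
$$
for every $a>0$ and every set $E\subset\R$ of finite measure.
\end{corollary}

\begin{proof}
If $E$ is bounded, the integral equals $\langle\mathcal S_a(c)x,y\rangle$ for a suitable $c$ with $|c|=\mathbf 1_E$. The general case follows by monotone convergence.
\end{proof}

\section{A $C_0$-semigroup on $L^2([0,1);X)$}\label{susp}

We now subordinate the functions of a Kreiss bounded operator $T$ to a semigroup, the usual suspension of $T$. Let $Y:=L^2([0,1);X)$. We extend each $f\in Y$ to $[0,\infty)$ by
$$
\widetilde f(u+n):=T^nf(u),\qquad u\in[0,1),\ n\in\N_0,
$$
and we define $S(t)f(u):=\widetilde f(u+t)$ for $t\ge0$. Let $J:X\to Y$ be the inclusion as constant functions, and let $Qf:=\int_0^1f(u)\,du$. Both operators have norm $1$. Finally, for $z\in\C_+$ we put
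$$
F(z):=\sum_{n=0}^\infty e^{-nz}T^n=e^z(e^z-T)^{-1},
$$
$$
\phi(z):=\left(\frac{1-e^{-z}}z\right)^2,\qquad\phi_0(z):=\int_0^1(1-t)e^{-zt}\,dt.
$$

\begin{proposition}\label{semigroup}
Let $T$ be Kreiss bounded with constant $K$. Then $(S(t))_{t\ge0}$ is a $C_0$-semigroup on $Y$ with growth bound at most $0$. The resolvent $R$ of its generator satisfies \eqref{halfplane} with constant $4K$, and
\begin{equation}\label{compress}
QR(z)J=\phi_0(z)I+\phi(z)e^z(F(z)-I),\qquad z\in\C_+.
\end{equation}
\end{proposition}

\begin{proof}
The extension of $S(t)f$ is $\widetilde f(\cdot+t)$, which gives the semigroup law. Strong continuity is the continuity of translations in $L^2_{\rm loc}$. For $n\le t<n+1$ we have $\|S(t)\|\le\max\{\|T^n\|,\|T^{n+1}\|\}$. Since the spectral radius of $T$ is at most $1$, the growth bound is at most $0$.

Let $z\in\C_+$, $a:=\re z$ and
$$
G(z):=\sum_{n=0}^\infty e^{-nz}T^{n+1}=e^z(F(z)-I).
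$$
Splitting the Laplace integral $R(z)f(u)=\int_u^\infty e^{-z(v-u)}\widetilde f(v)\,dv$ at the integers, we find
\begin{equation}\label{resolvent}
R(z)f(u)=\int_u^1e^{-z(v-u)}f(v)\,dv+e^{-z(1-u)}G(z)\int_0^1e^{-zv}f(v)\,dv.
\end{equation}
Taking $f$ constant and integrating in $u$ gives \eqref{compress}.

With $\rho:=e^a$, the Kreiss condition implies that
$$
\|G(z)\|\le\rho\left(\frac{K\rho}{\rho-1}+1\right)\le\frac{K\rho(2\rho-1)}{\rho-1}.
$$
For $1<\rho\le2$ this gives $(1-\rho^{-2})\|G(z)\|\le K(\rho+1)(2\rho-1)/\rho\le6K$. For $\rho=2$ it gives $\|G(z)\|\le6K$, and this bound extends to $\rho\ge2$ by the maximum principle in the variable $e^{-z}$. Thus $(1-e^{-2a})\|G(z)\|\le6K$ on $\C_+$.

By Young's inequality, the first term in \eqref{resolvent} has norm at most $\|f\|/a$ in $Y$. By the Cauchy--Schwarz inequality, the second has norm at most
$$
\frac{1-e^{-2a}}{2a}\,\|G(z)\|\,\|f\|\le\frac{3K}a\,\|f\|.
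$$
Hence $\|R(z)\|\le4K/a$.
\end{proof}

For uniformly convex $X$ and $K\ge1$ we define
\begin{equation}\label{epsilon}
\eps(X,K):=\frac15\,\delta_Y\left(\frac1{16K}\right)>0.
\end{equation}
If $X$ is a Hilbert space, so is $Y$, and then $\eps(X,K)\ge1/(10240K^2)$. We shall also need the inequality
\begin{equation}\label{lowerphi}
|1-e^{-z}|^2=4e^{-a}\left(\sinh^2\frac a2+\sin^2\frac s2\right)\ge\frac4{e\pi^2}|z|^2\ge\frac{|z|^2}7,
\end{equation}
valid for $z=a+is$ with $0<a\le1$ and $|s|\le\pi$.

\begin{theorem}\label{discrete}
Let $T$ be Kreiss bounded with constant $K$ on a uniformly convex space $X$, and let $\eps=\eps(X,K)$. If $0<a\le1$, $E\subset[-\pi,\pi]$ is measurable, and $x\in X$, $y\in X^*$ have norm at most $1$, then
$$
\int_E|\langle F(a+is)x,y\rangle|\,ds\le65K\left(\frac{|E|}a\right)^{1-\eps}.
$$
\end{theorem}

\begin{proof}
Let $|c|\le\mathbf 1_E$, write $z=a+is$, and set
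$$
c_*(s):=\frac{e^{-z}c(s)}{\phi(z)}\quad(s\in E),\qquad c_*(s):=0\quad(s\notin E),\qquad\kappa:=\int_E\left(c(s)-\phi_0(z)c_*(s)\right)ds.
$$
From \eqref{compress} and \eqref{HP} we obtain the subordination formula
\begin{equation}\label{subordination}
\int_Ec(s)F(z)x\,ds=\kappa x+Q\mathcal S_a(c_*)Jx=\kappa x+Q\int_0^\infty e^{-at}\,\widehat{c_*}(t)\,S(t)Jx\,dt.
\end{equation}
By \eqref{lowerphi} we have $|c_*|\le7\cdot\mathbf 1_E$. Theorem \ref{main}, applied on $Y$ with constant $4K$, gives
$$
\|\mathcal S_a(c_*)\|\le56K(|E|/a)^{1-\eps}.
$$
Moreover $|\phi_0|\le1/2$, so that $|\kappa|\le\frac92|E|$. Since $a\le1$ and $|E|^\eps\le(2\pi)^\eps\le2$, it follows that $|\kappa|\le9(|E|/a)^{1-\eps}$. To finish, choose $c$ so that $c(s)\langle F(z)x,y\rangle=|\langle F(z)x,y\rangle|$ on $E$.
\end{proof}

\section{Ces\`aro means of Kreiss bounded operators}\label{means}

The Ces\`aro means have the generating function
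\begin{equation}\label{generating}
\sum_{n=0}^\infty k^{\alpha+1}(n)M_n^\alpha(T)\zeta^n=(1-\zeta)^{-\alpha}\sum_{n=0}^\infty\zeta^nT^n.
\end{equation}
Hence, for a Kreiss bounded operator $T$ and $n\in\N$,
\begin{equation}\label{cauchy}
k^{\alpha+1}(n)M_n^\alpha(T)=\frac e{2\pi}\int_{-\pi}^\pi e^{ins}(1-e^{-z})^{-\alpha}F(z)\,ds,\qquad z=\frac1n+is.
\end{equation}
This formula also holds for $\alpha=0$, with $T^n$ on the left. So powers and Ces\`aro means are both of the form \eqref{subordination}.

\begin{theorem}\label{cesaro}
Let $T$ be Kreiss bounded with constant $K$ on a uniformly convex space $X$. Let $\eps=\eps(X,K)$ and $1-\eps<\alpha\le1$. Then
\begin{itemize}
\item[(i)] $\|T^n\|\le180Kn^{1-\eps}$ for $n\in\N$;
\item[(ii)] $\|M_n^\alpha(\gamma T)\|\le450K/(\alpha-1+\eps)$ for $n\in\N_0$ and $|\gamma|=1$;
\item[(iii)] the sequence $(M_n^\alpha(T)x)_{n\ge0}$ converges in norm for every $x\in X$.
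\end{itemize}
\end{theorem}

\begin{proof}
Let $n\in\N$ and $z=1/n+is$. Take $x\in X$ and $y\in X^*$ of norm at most $1$, and put $r(s):=\langle F(z)x,y\rangle$.

(i) Theorem \ref{discrete} with $E=[-\pi,\pi]$ gives
\begin{equation}\label{total}
\int_{-\pi}^\pi|r(s)|\,ds\le65K(2\pi n)^{1-\eps}.
\end{equation}
We insert this in \eqref{cauchy} with $\alpha=0$, and we note that $65e<180$.

(ii) The case $n=0$ is trivial. Since $\gamma T$ has the same Kreiss constant as $T$, we may take $\gamma=1$. Let $\vartheta:=\alpha-1+\eps\in(0,1)$. We apply Theorem \ref{discrete} to the parts of $[-\pi,\pi]$ where $n|s|\le1$ and where $2^j<n|s|\le2^{j+1}$, $j\in\N_0$. This gives
$$
\int_{-\pi}^\pi|z|^{-\alpha}|r(s)|\,ds\le65Kn^\alpha\left(2+\sum_{j=0}^\infty2^{-j\alpha}2^{(j+1)(1-\eps)}\right)\le\frac{390Kn^\alpha}\vartheta,
$$
where we have used that $1-2^{-\vartheta}\ge\vartheta/2$. By the log-convexity of the Gamma function,
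$$
k^{\alpha+1}(n)=\frac{\Gamma(n+1+\alpha)}{\Gamma(1+\alpha)\Gamma(n+1)}\ge\frac{n^\alpha}{\Gamma(1+\alpha)}\ge n^\alpha.
$$
Now \eqref{cauchy} and \eqref{lowerphi} yield
$$
\|M_n^\alpha(T)\|\le\frac{390\,e\sqrt7}{2\pi}\cdot\frac K\vartheta\le\frac{450K}\vartheta.
$$

(iii) The space $X$ is reflexive, the means $M_n^1(T)$ are bounded by (ii), and $T^n/n\to0$ by (i). By the mean ergodic theorem \cite[Section 2.1]{Krengel},
$$
X=\ker(I-T)\oplus\overline{(I-T)X}.
$$
The operators $M_n^\alpha(T)$ act as the identity on the first summand. In view of (ii), it suffices to prove that $\|M_n^\alpha(T)(I-T)\|\to0$. We have
$$
F(z)(I-T)=e^z\left(I-(1-e^{-z})F(z)\right).
$$
As $|1-e^{-z}|^{1-\alpha}\le2$, formulas \eqref{cauchy}, \eqref{lowerphi} and \eqref{total} show that
$$
k^{\alpha+1}(n)\|M_n^\alpha(T)(I-T)\|=O\left(\log(n+1)+n^{1-\eps}\right)=o(n^\alpha),
$$
as required.
\end{proof}

\begin{corollary}\label{equiv}
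For a bounded operator $T$ on a super-reflexive space, the following are equivalent.
\begin{itemize}
\item[(i)] $T$ is Kreiss bounded.
\item[(ii)] $T$ is uniformly Kreiss bounded, that is, $\sup_{n\ge0,\,|\gamma|=1}\|M_n^1(\gamma T)\|<\infty$.
\item[(iii)] There is $\alpha\in(0,1)$ such that $\sup_{n\ge0,\,|\gamma|=1}\|M_n^\alpha(\gamma T)\|<\infty$.
\end{itemize}
In that case $T$ is mean ergodic and $\|T^n\|=O(n^{1-\eps})$ for some $\eps>0$.
\end{corollary}

\begin{proof}
All these properties are unchanged by an equivalent renorming. Hence Theorem \ref{cesaro} shows that (i) implies the other assertions.

Conversely, suppose that $\|M_n^\alpha(\gamma T)\|\le C$ for some $\alpha>0$ and all $n$ and $\gamma$. By \eqref{generating}, the series $\sum_n\rho^n\gamma^nT^n$ converges for $0<\rho<1$, and its norm is at most
$$
C(1-\rho)^\alpha\sum_{n=0}^\infty k^{\alpha+1}(n)\rho^n=\frac C{1-\rho}.
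$$
This is the Kreiss condition.
\end{proof}

\begin{remark}
For a finitely supported sequence $f$, let $W^\alpha f(n):=\sum_{j\ge n}k^{-\alpha}(j-n)f(j)$ be its fractional difference. Then
$$
\sum_{j\ge0}f(j)T^j=\sum_{n\ge0}W^\alpha f(n)\,k^{\alpha+1}(n)M_n^\alpha(T).
$$
So every Kreiss bounded operator on a super-reflexive space has a bounded functional calculus on the algebra $\tau_1^\alpha$ of \cite{ALMV,AM}, for some $\alpha<1$.
\end{remark}

\section{Sublinear growth in the Kreiss matrix theorem}\label{kreiss}

We come to the principal result. An operator is algebraic of degree at most $N$ if it is annihilated by a nonzero polynomial of degree at most $N$. This covers all $N\times N$ matrices.

\begin{theorem}\label{matrix}
Let $X$ be uniformly convex, and let $T$ and $A$ be bounded operators on $X$ which are algebraic of degree at most $N$.
\begin{itemize}
\item[(i)] If $T$ is Kreiss bounded with constant $K$, then
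$$
\sup_{n\ge0}\|T^n\|\le300KN^{1-\eps},\qquad\eps=\eps(X,K).
$$
In particular, $P(N,K)\le300KN^{1-1/(10240K^2)}$.
\item[(ii)] If $A$ satisfies \eqref{halfplane}, then
$$
\sup_{t\ge0}\|e^{tA}\|\le9KN^{1-\eps},\qquad\eps=\tfrac15\delta_X\left(\tfrac1{4K}\right).
$$
In a Hilbert space $\eps\ge1/(640K^2)$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $x\in X$ and $y\in X^*$ of norm at most $1$. If $\mu$ is the minimal polynomial of $T$, then $\mu(\lambda)(\lambda-T)^{-1}$ is a polynomial in $\lambda$ of degree less than $\deg\mu$, and the zeros of $\mu$ are eigenvalues of $T$. The same applies to $A$. The cases $n=0$ and $t=0$ are trivial.

(i) Let $n\in\N$ and $r(s):=\langle F(1/n+is)x,y\rangle$. Then $r(s)=p(e^{is})/q(e^{is})$, where $p$ and $q$ are polynomials of degree at most $N$ and $q$ has no zeros on the unit circle. For $\xi\in\R$, the solutions of $\re r(s)=\xi$ are the zeros of
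$$
\re\left(p(e^{is})\overline{q(e^{is})}\right)-\xi|q(e^{is})|^2.
$$
This is a trigonometric polynomial of degree at most $N$, so it vanishes identically or has at most $2N$ zeros in a period. The same argument applies to $\im r$. Thus condition (ii) of Lemma \ref{osc} holds.

Condition (i) of that lemma holds with $t=n$ and $B=65K$, by Theorem \ref{discrete}. From \eqref{cauchy} with $\alpha=0$ we conclude that
$$
|\langle T^nx,y\rangle|=\frac e{2\pi}\left|\int_{-\pi}^\pi e^{ins}r(s)\,ds\right|\le\frac{650e}{2\pi}KN^{1-\eps}\le300KN^{1-\eps}.
$$

(ii) Let $t>0$ and $r(s):=\langle R(1/t+is)x,y\rangle$. Now $r=p/q$ with $\deg p<\deg q\le N$, and $q$ has no real zeros. The equations $\re r=\xi$ and $\im r=\xi$ are polynomial equations of degree at most $2N$. By Corollary \ref{scalar}, Lemma \ref{osc} applies with $B=2K$. The inversion formula for the Laplace transform gives
$$
|\langle e^{tA}x,y\rangle|=\frac e{2\pi}\left|\lim_{L\to\infty}\int_{-L}^Le^{ist}r(s)\,ds\right|\le\frac{20e}{2\pi}KN^{1-\eps}\le9KN^{1-\eps}.\qedhere
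$$
\end{proof}

\begin{remark}
The modulus of convexity does not decrease on passing to a subspace. Hence, for $1<p<\infty$, the bound in (i) holds for the $\ell^p$ norm on $\C^N$ with $\eps=\eps(\ell^p,K)$, which does not depend on $N$.
\end{remark}

\section{Weighted shifts, final comments}\label{final}

We finish by examining how far these results can be improved. The next matrices are a variant of the weighted shifts of Bonilla and M\"uller \cite{BM}; see also \cite{STW}. We insert a damping factor $\eta$ between the two halves of the weight, which brings the Kreiss constant down to order $1/\eta$.

\begin{theorem}\label{lower}
If $K\ge10$ and $N\in\N$, then $P(N,K)\ge K^{-1}N^{1-25/K^2}$.
\end{theorem}

\begin{proof}
The case $N=1$ is trivial. For $N\ge2$ put $n:=\lfloor N/2\rfloor\ge N/3$, $\eta:=5/K\le1/2$ and $b:=(1-\eta^2)/2$. We work on $\C^{2n}$; if $N$ is odd we add a zero block. Define
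$$
v_j:=j^b\quad(1\le j\le n),\qquad v_j:=\eta\,n^{2b}(2n+1-j)^{-b}\quad(n<j\le2n),
$$
and let $Te_j:=(v_{j+1}/v_j)e_{j+1}$ for $j<2n$, and $Te_{2n}:=0$. Then
\begin{equation}\label{large}
\|T^{2n-1}\|=\frac{v_{2n}}{v_1}=\eta\,n^{1-\eta^2}\ge K^{-1}N^{1-25/K^2}.
\end{equation}
It remains to check that $T$ is Kreiss bounded with constant $K$.

For $m\in\N$, the matrix $\Sigma_m:=I+T+\dots+T^{m-1}$ has entry $v_l/v_j$ in row $l$ and column $j$ if $0\le l-j<m$, and its other entries vanish. We split it into $n\times n$ blocks. We shall use that
$$
\sum_{j=1}^Lj^{-2b}\le\frac{L^{\eta^2}}{\eta^2},\qquad L\in\N,
$$
and that a matrix supported on $m$ diagonals has norm at most $m$ times the largest modulus of its entries.

In the first diagonal block the nonzero entries are $(l/j)^b$. In the columns $j\ge m$ they are at most $\sqrt2$, so these columns form a matrix of norm at most $\sqrt2\,m$. The columns $j<m$ form a matrix whose Hilbert--Schmidt norm is at most
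$$
\Big(\sum_{l=1}^{2m}l^{2b}\Big)^{1/2}\Big(\sum_{j=1}^mj^{-2b}\Big)^{1/2}\le\frac{2m}\eta.
$$
Hence this block has norm at most $3m/\eta$. The second diagonal block has the same norm, since it is the transpose of the first with the order of the basis reversed.

In the lower left block put $l':=2n+1-l$. The entries are $\eta n^{2b}(jl')^{-b}$ when $j+l'>2n+1-m$, and zero otherwise. If $m\ge n/2$, the Hilbert--Schmidt norm is at most
$$
\eta\,n^{2b}\sum_{j=1}^nj^{-2b}\le\frac n\eta\le\frac{2m}\eta.
$$
If $m<n/2$, the nonzero entries have $j,l'>n/2$. They are therefore at most $2\eta\le1$, and the block has norm at most $m$. Altogether, $\|\Sigma_m\|\le5m/\eta=Km$.

Let $|\lambda|=\rho>1$. The entries of $(\lambda-T)^{-1}$ are dominated in modulus by those of
$$
(\rho-T)^{-1}=(\rho-1)\sum_{m=1}^\infty\rho^{-m-1}\Sigma_m.
$$
Thus $\|(\lambda-T)^{-1}\|\le K(\rho-1)\sum_{m\ge1}m\rho^{-m-1}=K/(\rho-1)$.
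\end{proof}

\begin{remark}
The orthogonal sum of these matrices over $n\in\N$ is a Kreiss bounded operator $T$ with constant $K$ on a Hilbert space. By \eqref{generating}, and since $k^{-\alpha}$ is summable, $(C,\alpha)$-boundedness implies $\|T^n\|=O(n^\alpha)$. So \eqref{large} shows that $T$ is not $(C,\alpha)$-bounded for any $\alpha<1-25/K^2$. On Hilbert spaces, the gap in Theorem \ref{cesaro} therefore has the optimal order $K^{-2}$ as well.
\end{remark}

Some geometric hypothesis is necessary, as the following known example shows (compare \cite{Kraai}).

\begin{example}
Let $X_N$ be $\C^N$ with the norm $\|x\|:=|x_0|+\sum_{j=1}^{N-1}|x_j-x_{j-1}|$, which is isometric to $\ell^1_N$. Let $(T_Nx)_j:=e^{i\pi j/N}x_j$. The norm of a multiplication operator on $X_N$ is at most the maximum modulus of the multiplier plus its variation. Hence
$$
\|(\lambda-T_N)^{-1}\|\le\frac1{|\lambda|-1}+\int_0^{2\pi}\frac{ds}{|\lambda-e^{is}|^2}\le\frac{1+\pi}{|\lambda|-1},\qquad|\lambda|>1.
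$$
On the other hand, testing on a constant vector gives $\|T_N^N\|\ge2N-1$. The operator $T=\bigoplus_NT_N$ on the $\ell^2$-sum of the spaces $X_N$ is Kreiss bounded, and $\|T^n\|\ge2n-1$ for all $n\in\N$. This space is reflexive, so super-reflexivity cannot be weakened to reflexivity in Corollary \ref{equiv}.
\end{example}

Let $\omega(K):=\limsup_{N\to\infty}\log P(N,K)/\log N$. Theorems \ref{matrix} and \ref{lower} say that
$$
\frac1{10240}\le K^2\left(1-\omega(K)\right)\le25,\qquad K\ge10.
$$
We have not tried to optimize these constants. Our method leaves the following questions unanswered.
\begin{itemize}
\item[(i)] Does $K^2(1-\omega(K))$ converge as $K\to\infty$, and to what limit?
\item[(ii)] How does $\omega(K)$ behave as $K\to1^+$?
\item[(iii)] Do the equivalences of Corollary \ref{equiv} hold on every Banach space of nontrivial type?
\end{itemize}

\begin{thebibliography}{99}

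\bibitem{ALMV} L. Abadias, C. Lizama, P. J. Miana and M. P. Velasco. {\it Ces\`aro sums and algebra homomorphisms of bounded operators.} Israel J. Math. {\bf 216} (2016), 471--505.

\bibitem{AM} L. Abadias and P. J. Miana. {\it Generalized Ces\`aro operators, fractional finite differences and Gamma functions.} arXiv:1704.06859 (2017).

\bibitem{Arnold} L. Arnold. Preprint on polynomial gaps below linear growth for Kreiss bounded semigroups and operators, 2026. (Cited from memory; not used in the proofs.)

\bibitem{BM} A. Bonilla and V. M\"uller. {\it Kreiss bounded and uniformly Kreiss bounded operators.} Rev. Mat. Complut. {\bf 34} (2021), 469--487.

\bibitem{CCEL} G. Cohen, C. Cuny, T. Eisner and M. Lin. {\it Resolvent conditions and growth of powers of operators.} J. Math. Anal. Appl. {\bf 487} (2020), 124035.

\bibitem{Cuny} C. Cuny. {\it Resolvent conditions and growth of powers of operators on $L^p$ spaces.} Pure Appl. Funct. Anal. {\bf 5} (2020), 1025--1038.

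\bibitem{Day} M. M. Day. {\it Some more uniformly convex spaces.} Bull. Amer. Math. Soc. {\bf 47} (1941), 504--507.

\bibitem{Enflo} P. Enflo. {\it Banach spaces which can be given an equivalent uniformly convex norm.} Israel J. Math. {\bf 13} (1972), 281--288.

\bibitem{GG} V. I. Gurarii and N. I. Gurarii. {\it Bases in uniformly convex and uniformly smooth Banach spaces.} Izv. Akad. Nauk SSSR Ser. Mat. {\bf 35} (1971), 210--215.

\bibitem{James} R. C. James. {\it Super-reflexive spaces with bases.} Pacific J. Math. {\bf 41} (1972), 409--419.

\bibitem{Kraai} J. F. B. M. Kraaijevanger. {\it Two counterexamples related to the Kreiss matrix theorem.} BIT {\bf 34} (1994), 113--119.

\bibitem{Kreiss} H.-O. Kreiss. {\it \"Uber die Stabilit\"atsdefinition f\"ur Differenzengleichungen die partielle Differentialgleichungen approximieren.} BIT {\bf 2} (1962), 153--181.

\bibitem{Krengel} U. Krengel. {\it Ergodic Theorems.} De Gruyter, Berlin, 1985.

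\bibitem{LT} R. J. LeVeque and L. N. Trefethen. {\it On the resolvent condition in the Kreiss matrix theorem.} BIT {\bf 24} (1984), 584--591.

\bibitem{MS} C. A. McCarthy and J. Schwartz. {\it On the norm of a finite Boolean algebra of projections, and applications to theorems of Kreiss and Morton.} Comm. Pure Appl. Math. {\bf 18} (1965), 191--201.

\bibitem{MSZ} A. Montes-Rodr\'iguez, J. S\'anchez-\'Alvarez and J. Zem\'anek. {\it Uniform Abel--Kreiss boundedness and the extremal behaviour of the Volterra operator.} Proc. London Math. Soc. {\bf 91} (2005), 761--788.

\bibitem{Nikolski} N. Nikolski. {\it Sublinear dimension growth in the Kreiss Matrix Theorem.} Algebra i Analiz {\bf 25} (2013), no. 3, 3--51; St. Petersburg Math. J. {\bf 25} (2014), 361--396.

\bibitem{Spijker} M. N. Spijker. {\it On a conjecture by LeVeque and Trefethen related to the Kreiss matrix theorem.} BIT {\bf 31} (1991), 551--555.

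\bibitem{STW} M. N. Spijker, S. Tracogna and B. D. Welfert. {\it About the sharpness of the stability estimates in the Kreiss matrix theorem.} Math. Comp. {\bf 72} (2003), 697--713.

\bibitem{SW1} J. C. Strikwerda and B. A. Wade. {\it Ces\`aro means and the Kreiss matrix theorem.} Linear Algebra Appl. {\bf 145} (1991), 89--106.

\bibitem{SW2} J. C. Strikwerda and B. A. Wade. {\it A survey of the Kreiss matrix theorem for power bounded families of matrices and its extensions.} Banach Center Publ. {\bf 38} (1997), 339--360.

\bibitem{Tadmor} E. Tadmor. {\it The equivalence of $L_2$-stability, the resolvent condition, and strict $H$-stability.} Linear Algebra Appl. {\bf 41} (1981), 151--159.

\end{thebibliography}
\end{document}
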